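\documentclass[12pt]{amsart}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\usepackage{amssymb}
\begin{document}
\baselineskip 15 pt

\title[Tameness problem for free algebras]
{The tameness problem for automorphisms of free associative algebras is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a field of any characteristic and let $n\geq 85$.
We prove that no algorithm decides whether a given automorphism of
the free associative algebra $K\langle x_1,\ldots,x_n\rangle$ is tame.
This holds already for automorphisms with integer coefficients which
move only two variables and become tame after one new variable is added.
It is also undecidable whether a given coordinate is equivalent to a
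variable under a tame automorphism.

The proof combines leading parts of noncommutative partial derivatives
with a simulation of Turing machines by linear equations in free bimodules.
It shows that peak reduction is impossible in these ranks: the degrees
which one has to pass through in order to decompose a tame automorphism
are not bounded by any recursive function of its degree.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be any field and let $K\langle x_1,\ldots,x_n\rangle$ be the free
unitary associative algebra of rank $n$. An automorphism is elementary if
it fixes all variables but one, say $x_i$, and sends $x_i$ to
$\lambda x_i+p$, where $\lambda\in K^{\ast}$ and $p$ does not depend on $x_i$.
Products of elementary automorphisms are tame, and all other automorphisms
are wild. The image of a variable under a (tame) automorphism is a (tame)
coordinate. The same terminology is used for $K[x_1,\ldots,x_n]$.
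The {\it tameness problem} asks for an algorithm which recognizes the tame
automorphisms among all automorphisms.

In rank two every automorphism is tame. This is due to Jung \cite{J} and
van der Kulk \cite{K} for $K[x,y]$, and to Czerniakiewicz \cite{Cz} and
Makar-Limanov \cite{M1} for $K\langle x,y\rangle$. Moreover, one has complete
control of the degrees along a reduced decomposition of an automorphism.
Such control, known as {\it peak reduction}, underlies the
algorithms for automorphic equivalence found by Makar-Limanov, Shpilrain, and Yu
\cite{MSY} for $K[x,y]$ and by Drensky and Yu \cite{DY1} for
$K\langle x,y\rangle$.

In rank three and characteristic 0, Shestakov and Umirbaev \cite{SU} proved
that the degree of a nonaffine tame automorphism of $K[x,y,z]$ can always be
lowered by a reduction of one of a few explicit types. This solves
the tameness problem for $K[x,y,z]$ and shows that the Nagata
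automorphism is wild. For positive characteristic see Kuroda \cite{Ku}.
Umirbaev \cite{U2} deduced that, in characteristic 0, the Anick automorphism
\[
(x+z(xz-zy),\ y+(xz-zy)z,\ z)
\]
of $K\langle x,y,z\rangle$ is wild, and Drensky and Yu \cite{DY2} showed that
its first two coordinates are wild. These papers also give an effective test of
tameness for the automorphisms of $K\langle x,y,z\rangle$ which fix $z$ and are
linear in $x$ and $y$. It is natural to look for a reduction theory, or at least
for some test of tameness, in every rank. For $n\geq 4$ even the existence of
wild automorphisms of $K\langle x_1,\ldots,x_n\rangle$ is listed as an open
question in the recent paper \cite{U3}.

In the present paper we show that no such test exists. Over any field and for
every $n\geq 85$, the tameness problem for $K\langle x_1,\ldots,x_n\rangle$ is
undecidable, and so is the problem whether a given coordinate is tame
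(Theorem \ref{main theorem}). Moreover, there is no recursive bound for the
peaks in a decomposition of a tame automorphism (Corollary \ref{no peak reduction}).

Our automorphisms are close to that of Anick. For a polynomial
$u=u_1\cdots u_r$ in the variables $z_1,\ldots,z_m$ we consider
\[
\sigma_u=(x+u(xu-uy)^2,\ y+(xu-uy)^2u,\ z_1,\ldots,z_m).
\]
If a tame change of $z_1,\ldots,z_m$ removes one of these variables from $u$,
then $\sigma_u$ is tame by the well known trick of Smith \cite{S}.
The main step is a partial converse (Theorem \ref{criterion}): if $\sigma_u$ is
tame, then the Jacobian matrix of $u_1,\ldots,u_r$ has a nonzero kernel.
We then choose the $u_i$ so that the vectors of this kernel record halting
computations of a Turing machine, and a halting computation allows one to remove a
variable.

Several tools are borrowed. The partial derivatives are those of Dicks and Lewin
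\cite{DL}, and for their coassociativity see Joni and Rota \cite{JR} and Voiculescu
\cite{V}. The passage from a locally nilpotent derivation to its leading part on
a singular graded algebra is the method of Makar-Limanov \cite{M2} in
commutative algebra; see also \cite{DHM} for its use in the study of leading
terms of invariants. We apply it to all partial derivatives of a free
generating set at once. The idea that a product of two free objects can simulate
computations goes back to Mihailova \cite{Mi}, and undecidable problems for
subalgebras of free associative algebras were found by Umirbaev \cite{U1}.
We do not use the theory of Shestakov and Umirbaev.

\section{Preliminaries}

Automorphisms are composed as maps, and the degree of an automorphism is the
maximum of the degrees of the images of the variables. A {\it basis} of a free
algebra is an ordered free generating set. If $\varphi=\rho_1\cdots\rho_l$ with
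elementary $\rho_j$, then the images of the variables under the partial products
$\rho_1\cdots\rho_j$, $0\leq j\leq l$, form a chain of bases. Each of them is
obtained from the preceding one, $(f_1,\ldots,f_n)$, by a replacement
\begin{equation}\label{elementary step}
f_i\longmapsto\lambda f_i+p(f_1,\ldots,f_{i-1},f_{i+1},\ldots,f_n),
\quad\lambda\in K^{\ast}.
\end{equation}
The {\it height} of the decomposition is the maximum of the degrees of the
partial products and of their inverses.

Unless stated otherwise, words are ordered by length and then lexicographically.
The leading word of a product is the product of the leading words.

\begin{lemma}\label{independence}
Let $Z$ and $V$ be disjoint sets of variables and let
$g_1,\ldots,g_r\in K\langle Z\cup V\rangle$ be nonzero. Assume that the leading
word of each $g_i$ contains a letter of $V$, and that no letter of $V$ occurs in
two of these words. Then $Z\cup\{g_1,\ldots,g_r\}$ freely generates a subalgebra.
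\end{lemma}

\begin{proof}
Let $W_i$ be the leading word of $g_i$. If $p_0,\ldots,p_k$ are words in $Z$,
the leading word of $p_0g_{i_1}p_1\cdots g_{i_k}p_k$ is
$p_0W_{i_1}p_1\cdots W_{i_k}p_k$. Its first letter from $V$ determines $i_1$ and
the position of $W_{i_1}$, hence also $p_0$. Continuing in this way we recover
all $i_j$ and $p_j$. So different products have different leading words.
\end{proof}

Let $G$ be a subalgebra of a free algebra $F$ and let $t$ be a new variable.
We identify $g_0\otimes\cdots\otimes g_k\in G^{\otimes(k+1)}$ with the element
$g_0tg_1\cdots tg_k$ of the free algebra $F\ast K[t]$. In this way tensors can be
multiplied, there are no zero divisors, and each $G^{\otimes(k+1)}$ is a
$G$-bimodule. A {\it double derivation} of $G$ is a linear map
$\Delta:G\to G\otimes G$ such that $\Delta(fg)=\Delta(f)g+f\Delta(g)$.
We define $\Delta^k:G\to G^{\otimes(k+1)}$ by $\Delta^0=1$ and
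$\Delta^{k+1}=(1^{\otimes k}\otimes\Delta)\Delta^k$. Induction gives
\begin{equation}\label{Leibniz}
\Delta^k(fg)=\sum_{i+j=k}\Delta^i(f)\Delta^j(g).
\end{equation}
Two double derivations $\Delta$ and $\Delta'$ {\it commute} if
\begin{equation}\label{commutation}
(\Delta\otimes 1)\Delta'=(1\otimes\Delta')\Delta,\quad
(\Delta'\otimes 1)\Delta=(1\otimes\Delta)\Delta'.
\end{equation}
We call $\Delta$ {\it admissible} if it commutes with itself and every $g\in G$ is
annihilated by some $\Delta^k$. In this case, for $g\not=0$, we denote by
$\deg_{\Delta}g$ the largest $k$ with $\Delta^kg\not=0$.

The partial derivatives $\partial_1,\ldots,\partial_n$ of a basis
$(f_1,\ldots,f_n)$ of a free algebra are the double derivations defined by
$\partial_if_i=1\otimes 1$ and $\partial_if_j=0$ for $j\not=i$.
They are admissible and commute pairwise. Indeed, both
$(\partial_i\otimes 1)\partial_j$ and $(1\otimes\partial_j)\partial_i$ act on a
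word in $f_1,\ldots,f_n$ by replacing with $t$, in all possible ways,
an occurrence of $f_i$ and a later occurrence of $f_j$.

\begin{lemma}\label{admissible}
Let $\Delta$ be an admissible double derivation of $G$.

{\rm (i)} For nonzero $f,g$ we have
$\deg_{\Delta}(fg)=\deg_{\Delta}f+\deg_{\Delta}g$. In particular,
$\Delta(fg)=0$ implies $\Delta f=\Delta g=0$.

{\rm (ii)} If $\deg_{\Delta}g=k\geq 1$, then $\Delta g\in N\otimes N$, where
$N=\ker\Delta^k$ consists of $0$ and the elements $f$ with $\deg_{\Delta}f<k$.

{\rm (iii)} If $\Delta'$ commutes with $\Delta$, then
$\Delta'(\ker\Delta)\subseteq\ker\Delta\otimes\ker\Delta$.
\end{lemma}

\begin{proof}
Part (i) follows from (\ref{Leibniz}) and the absence of zero divisors.
Since $\Delta$ commutes with itself, we have
$\Delta^{k+1}=(\Delta^k\otimes 1)\Delta=(1\otimes\Delta^k)\Delta$, and this gives
(ii). If $\Delta g=0$, then by (\ref{commutation}) both $\Delta\otimes 1$ and
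$1\otimes\Delta$ annihilate $\Delta'g$, which is (iii).
\end{proof}

\begin{lemma}\label{one variable}
Let $\Delta$ be an admissible double derivation of $K\langle Z,v\rangle$ such that
$\Delta Z=0$ and $\Delta v\not=0$. Then $\ker\Delta=K\langle Z\rangle$ and
$\Delta v\in K\langle Z\rangle\otimes K\langle Z\rangle$.
\end{lemma}

\begin{proof}
Let $k=\deg_{\Delta}v\geq 1$. Let $g$ have degree $r$ in $v$ and let $g_r(Z,v)$ be
its component of this degree. By (\ref{Leibniz}), $\deg_{\Delta}g\leq rk$ and
$\Delta^{rk}g=g_r(Z,\Delta^kv)$. Every word of $\Delta^kv$ contains $t$, so the
latter element is nonzero by Lemma \ref{independence}. Hence $\deg_{\Delta}g=rk$.
This gives the first statement and, together with Lemma \ref{admissible} (ii),
the second.
\end{proof}

From now on we fix the notation
\[
C=K\langle z_1,\ldots,z_m\rangle,\quad A=K\langle x,y,z_1,\ldots,z_m\rangle,
\quad n=m+2,
\]
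a nonzero element $u\in C$ without constant term, and
\[
w=xu-uy\in A.
\]
If $p$ belongs to the subalgebra generated by $C$ and $w$, let $\varepsilon_p$ be
the endomorphism of $A$ which fixes $C$ and sends $x$ to $x+up$ and $y$ to $y+pu$.
It fixes $w$. Hence $\varepsilon_p\varepsilon_q=\varepsilon_{p+q}$ and
$\varepsilon_p$ is an automorphism. The automorphism from the introduction is
$\sigma_u=\varepsilon_{w^2}$. The next lemma is the trick of Smith \cite{S}.

\begin{lemma}\label{Smith}
If $\psi u$ does not depend on one of the variables $z_i$ for some tame
automorphism $\psi$ of $C$, then $\sigma_u$ is tame.
\end{lemma}

\begin{proof}
Extend $\psi$ to $A$ by fixing $x$ and $y$. Since
$\psi\sigma_u\psi^{-1}=\sigma_{\psi u}$, we may assume that $u$ itself does not
depend on $z=z_i$. Then the automorphism $\rho$ which sends $z$ to $z+w^2$ and
fixes the other variables is elementary, and $\varepsilon_z$ is a product of two
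elementary automorphisms. Evaluating on the variables we obtain
$\rho\varepsilon_z\rho^{-1}=\varepsilon_{z+w^2}$. Hence
$\sigma_u=\varepsilon_z^{-1}\rho\varepsilon_z\rho^{-1}$.
\end{proof}

We shall use a filtration of $A$ in which $w$ is smaller than $x$ and $y$, but
$w^2$ is larger. Order the pairs $(i,j)\in{\mathbb Z}^2$ first by $i+j$ and then
by $i$. Consider $w$ as an additional letter and assign the bidegree $(0,0)$ to
all $z_i$, the bidegree $(1,0)$ to $x$ and $y$, and the bidegree $(0,1)$ to $w$.
We compare the algebra
\[
A=K\langle x,y,w,z_1,\ldots,z_m\rangle/(xu-uy-w)
\]
with the bigraded algebra, which from now on is denoted by $G$,
\[
G=K\langle x,y,w,z_1,\ldots,z_m\rangle/(xu-uy).
\]
Let $U$ be the leading word of $u$. Order the words in $x,y,w,z_1,\ldots,z_m$
by bidegree, then by length, and then lexicographically with $x$ as the largest
letter. Both defining relations have the leading word $xU$, which does not
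overlap with itself. By the diamond lemma \cite{B}, the {\it normal words},
i.e., the words without a subword $xU$, form a vector space basis both of $A$ and
of $G$. The reduction of a word to normal form increases neither its bidegree nor
its length.

For $0\not=f\in A$ let $\nu(f)$ be the largest bidegree of a normal word in $f$.
The component of $f$ of this bidegree, considered as an element of $G$, is the
{\it leading form} $\overline{f}$. The two defining relations differ by a term
of smaller bidegree. Hence $G$ is the graded algebra associated with the
filtration $\nu$. Note that $\nu(f)=(0,0)$ if and only if $f\in C$.

Let $F=K\langle v,w,z_1,\ldots,z_m\rangle$ be the free algebra in which the new
variable $v$ has bidegree $(1,0)$. We denote by $C\langle v\rangle$ and
$C\langle w\rangle$ its subalgebras generated by $C,v$ and by $C,w$, respectively.

\begin{lemma}\label{embedding}
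The homomorphism $G\to F$ which fixes $C$ and $w$ and sends $x$ to $uv$ and $y$
to $vu$ is injective.
\end{lemma}

\begin{proof}
The leading word of the image of a normal word is obtained by the substitution
$x\mapsto Uv$, $y\mapsto vU$. Assume that two different normal words give the same
result. A word is determined by this result and by the information which
occurrences of $v$ come from $x$ and which from $y$. Consider the last occurrence
of $v$ for which this information differs. At this place the two words have the
form $pxq$ and $p'yq'$, and the result of the substitution in $q$ is the same as
in $Uq'$. All later occurrences of $v$ have the same origin in both words, so
$q=Uq'$. Then $pxq$ is not normal, which is a contradiction.
\end{proof}

We identify $G$ with its image in $F$. Thus $x=uv$ and $y=vu$ in $G$.

\begin{proposition}\label{derivations of G}
Let $\Delta$ be an admissible double derivation of $G$.

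{\rm (i)} We have $\Delta u=0$.

{\rm (ii)} If $\Delta C=0$, then $\Delta$ extends to an admissible double
derivation of $F$. If two such double derivations of $G$ commute, then so do
their extensions.
\end{proposition}

\begin{proof}
(i) Since $xu=uy$ in $G$, the left multiplication by $x$ acts on $G/uG$ and the
right multiplication by $y$ acts on $G/Gu$. We claim that the first of these
operators is injective. Let $xg=ug'$ with $g,g'\in G$. Then $vg=g'$ in $F$.
Let $\pi:F\to F$ be the linear map which removes the first letter from the words
beginning with $v$ and annihilates all other words. The algebra $G$ is spanned by
$C$ and the elements $cuvh$, $cvuh$, $cwh$, where $c\in C$, $h\in G$. Since $u$
has no constant term, $\pi(G)\subseteq uG$. Hence $g=\pi(g')\in uG$, as claimed.

Applying $\Delta$ to $xu=uy$ we obtain
\begin{equation}\label{differentiated relation}
\Delta(x)u+x\Delta(u)=\Delta(u)y+u\Delta(y).
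\end{equation}
Therefore the image $E$ of $\Delta u$ in $(G/uG)\otimes(G/Gu)$ satisfies $xE=Ey$.
Grade this space by the degree in $v$ of the first tensor factor. The
multiplication by $x$ is injective and raises this degree, while the
multiplication by $y$ preserves it. Hence $E=0$.

Assume that $k=\deg_{\Delta}u\geq 1$ and let $N=\ker\Delta^k$. By
Lemma \ref{admissible} (i), $N\cap uG=N\cap Gu=0$. So $N\otimes N$ embeds into
$(G/uG)\otimes(G/Gu)$. By Lemma \ref{admissible} (ii) it contains $\Delta u$.
Now $E=0$ gives $\Delta u=0$, which contradicts $k\geq 1$.

(ii) The equality (\ref{differentiated relation}) becomes $\Delta(x)u=u\Delta(y)$.
The right multiplication by $u$ is injective on $(F/uF)\otimes F$. Hence
$\Delta x=u\theta$ for some $\theta\in F\otimes F$, and then $\Delta y=\theta u$.
We extend $\Delta$ by $\Delta v=\theta$.

For any two double derivations $\Delta,\Delta'$ of $F$, the map
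$(\Delta\otimes 1)\Delta'-(1\otimes\Delta')\Delta$ is a derivation from $F$ to
$F^{\otimes 3}$, because the mixed terms $\Delta(f)\Delta'(g)$ in its value on
$fg$ cancel. If it vanishes on $G$, then it annihilates $u$ and $uv$, hence $v$,
and is zero. So the identities (\ref{commutation}) pass to the extensions.
Finally, $u\Delta^k(v)=\Delta^k(x)=0$ for large $k$, and (\ref{Leibniz}) shows
that the extension is admissible.
\end{proof}

The tensor powers of $A$ inherit the filtration $\nu$, and their associated graded
spaces are the tensor powers of $G$. For a nonzero double derivation $\partial$
of $A$ put
\[
\nu(\partial)=\max\{\nu(\partial g)-\nu(g)\mid
g\in\{x,y,w,z_1,\ldots,z_m\},\ \partial g\not=0\}.
\]
The Leibniz rule, applied to normal words, gives
$\nu(\partial f)\leq\nu(f)+\nu(\partial)$ whenever $\partial f\not=0$.
Hence $\partial$ induces a nonzero double derivation $\overline{\partial}$ of $G$
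which is homogeneous of bidegree $\nu(\partial)$. We call it the
{\it leading part} of $\partial$. The map induced by a composition of filtered
maps is the composition of the induced maps. Therefore the leading parts of
admissible double derivations are admissible, the leading parts of commuting
ones commute, and $\partial f=0$ implies $\overline{\partial}\,\overline{f}=0$.

Finally, we need a convenient form of the halting problem. By a theorem of
Rogozhin \cite{R}, there is a universal deterministic one-tape Turing machine
${\mathcal M}$ with 4 states and 6 tape symbols, including the blank. It halts
when there is no instruction for the current state and the scanned symbol.
An {\it input} is a configuration of ${\mathcal M}$ with finitely many nonblank
cells. No algorithm decides whether ${\mathcal M}$ halts on a given input.

Fix a finite alphabet containing two letters $a,b$. We denote the empty word by 1
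and the length of a word $\gamma$ by $\vert\gamma\vert$. Consider a finite list of
{\it rules}
\begin{equation}\label{rules}
(\mu_j,\alpha_j,\beta_j)\longrightarrow(\mu'_j,\alpha'_j,\beta'_j),
\quad j=0,1,\ldots,k,
\end{equation}
where $\mu_j,\mu'_j$ belong to a finite set of {\it modes} and
$\alpha_j,\beta_j,\alpha'_j,\beta'_j$ are words in $a,b$. The rules define a
directed graph $\Gamma$. Its vertices are the triples $(\mu,\alpha,\beta)$
consisting of a mode and two words in the whole alphabet. For every $j$ and all
words $\gamma,\delta$ in the whole alphabet, there is an edge $(j,\gamma,\delta)$
\[
\text{from}\quad(\mu_j,\alpha_j\gamma,\delta\beta_j)\quad
\text{to}\quad(\mu'_j,\alpha'_j\gamma,\delta\beta'_j).
\]

\begin{lemma}\label{machine}
From an input $I$ one can effectively construct rules {\rm (\ref{rules})} with
$k=80$ and with the following properties.

{\rm (i)} Every vertex of $\Gamma$ has at most one outgoing edge.

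{\rm (ii)} If ${\mathcal M}$ halts on $I$, then $\Gamma$ has a directed cycle which
consists of the edge $(0,1,1)$, taken once, and of edges $(j,\gamma,\delta)$ with
$j\geq 1$ and with $\gamma,\delta$ words in $a,b$.

{\rm (iii)} If $\Gamma$ has a directed cycle all of whose edges satisfy
$\vert\gamma\vert+\vert\delta\vert\leq d$, then ${\mathcal M}$ halts on $I$ after
at most $d$ steps.
\end{lemma}

\begin{proof}
We use the standard simulation of a tape by two stacks, with a mark added at each
step. Identify the six tape symbols and two new symbols $\#$ and $\ast$ with the
eight words of length 3 in $a,b$. In a vertex $(\mu,\alpha,\beta)$ we consider
$\alpha$ as the stack $L$, with top at its left end, and $\beta$ as the stack $R$,
with top at its right end. There are eight working modes $(p,S)$, where $p$ is a
state of ${\mathcal M}$ and $S\in\{L,R\}$, two erasing modes $E_L,E_R$, and a
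final mode $E$. In the modes $(p,S)$ and $E_S$ the stack $S$ is called active.
For each of these ten modes and each of the eight symbols $e$ we introduce one
rule, which applies when $e$ is on the top of the active stack.

In the mode $(p,S)$ the rules are the following.
\begin{itemize}
\item[(a)] If $e=\ast$, move it to the other stack and keep the mode.
\item[(b)] If $e=\#$, put a blank on top of it and keep the mode.
\item[(c)] If the instruction of ${\mathcal M}$ for $(p,e)$ is to write $e'$, to
move in the direction $S'$, and to enter the state $p'$, then remove $e$, put $e'$
and then $\ast$ on the stack opposite to $S'$, and pass to the mode $(p',S')$.
\item[(d)] If $e$ is a tape symbol and there is no instruction for $(p,e)$, then
remove $e$ and pass to the mode $E_L$.
\end{itemize}
In an erasing mode we remove $e$. The mode is kept if $e\not=\#$. If $e=\#$, we
pass from $E_L$ to $E_R$ and from $E_R$ to $E$. These are the rules
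$1,\ldots,80$, and they do not depend on $I$. The rule $0$ is
\[
(E,1,1)\longrightarrow((p_I,R),\alpha_I,\beta_I).
\]
Here $p_I$ is the state in $I$. Read from the top, $\alpha_I$ lists the cells to
the left of the head and $\beta_I$ lists the scanned cell and the cells to its
right. Both lists cover all nonblank cells on their side and end with $\#$.
Property (i) is clear.

Follow the path which starts with an edge $(0,\gamma,\delta)$. As long as the mode
is a working one, the two symbols $\#$ remain in place and the words
$\gamma,\delta$ below them are not touched. If we ignore the symbols $\ast$, the
parts of the stacks above $\#$ describe the tape, and the scanned cell is on the
top of the active stack. Each application of (c) performs one step of
${\mathcal M}$, and (a) and (b) can be applied only finitely many times in a row.
If ${\mathcal M}$ does not halt on $I$, the path stays in the working modes
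forever. If it halts after $T$ steps, the path reaches an edge of type (d) and
then the vertex $(E,\gamma,\delta)$. The case $\gamma=\delta=1$ gives (ii).
Moreover, when (d) is applied the stacks contain $T$ new symbols $\ast$. So this
edge $(j,\gamma',\delta')$ satisfies $\vert\gamma'\vert+\vert\delta'\vert\geq T$.

To obtain (iii), it remains to show that every directed cycle uses the rule 0.
Without this rule there is no return from $E_L,E_R,E$ to the working modes, and the
erasing rules decrease the total length of the stacks. So a cycle without the rule
0 uses only (a), (b), and (c). The rules (b) and (c) increase the total length and
(a) preserves it. Hence the cycle uses only (a). This is impossible because (a)
keeps the mode and shortens the active stack.
\end{proof}

\section{The main results}

Our first theorem gives a necessary condition for the tameness of $\sigma_u$.
The degree of an element of $C\otimes C$ is the maximum of
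$\vert\gamma\vert+\vert\delta\vert$ over the tensors of words
$\gamma\otimes\delta$ which occur in it, and similarly for other free algebras.

\begin{theorem}\label{criterion}
Let $K$ be any field, let $u_1,\ldots,u_r\in C$, and let $u=u_1\cdots u_r$ be
nonzero and without constant term. Assume that $x+u(xu-uy)^2$ is the image of a
variable under a tame automorphism of $A$ which has a decomposition of height $D$.
Then there is a nonzero double derivation $\Delta$ of $C$ such that
\[
\Delta u_1=\cdots=\Delta u_r=0
\]
and all $\Delta z_j$ have degree at most $(\deg u+1)D^2$.
\end{theorem}

\begin{proof}
Consider the chain of bases of $A$ given by the decomposition, and the leading
parts of all partial derivatives of all these bases.

{\it Case 1.} Assume that one of these leading parts does not annihilate $C$.
Let it be $\overline{\partial}_i$, for the basis $(f_1,\ldots,f_n)$.
By Proposition \ref{derivations of G} (i) and Lemma \ref{admissible} (i), it
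annihilates $u_1,\ldots,u_r$. Each $z_j$ is a polynomial of degree at most $D$ in
$f_1,\ldots,f_n$, and these have degree at most $D$. Hence $\partial_iz_j$ has
degree at most $D^2$. The reduction to normal form does not increase lengths, and
the embedding of $G$ into $F$ multiplies them by at most $\deg u+1$. So
$\overline{\partial}_iz_j\in F\otimes F$ has degree at most $(\deg u+1)D^2$.

The $C$-bimodule $F\otimes F$ is the direct sum of the bimodules
$C\omega\otimes\omega'C\cong C\otimes C$, where $\omega$ and $\omega'$ run over the
words which, respectively, do not begin and do not end with a letter $z_j$.
Restrict $\overline{\partial}_i$ to $C$ and take a nonzero projection to one of
these summands. This is the required $\Delta$.

{\it Case 2.} Assume that all these leading parts annihilate $C$. We shall obtain
a contradiction. We extend the leading parts to $F$ by
Proposition \ref{derivations of G} (ii), and take their kernels in $F$.
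Let us say that a partial derivative $\partial$ is {\it of the first kind} if
$\overline{\partial}v=0$. For such $\partial$ we have
$\overline{\partial}w\not=0$, and Lemma \ref{one variable} gives
\begin{equation}\label{first kind}
\ker\overline{\partial}=C\langle v\rangle.
\end{equation}
In Steps 1 and 2 we show that if one partial derivative of a basis
$(f_1,\ldots,f_n)$ of the chain is of the first kind, then all of them are.
Assume, to the contrary and after renumbering, that $\overline{\partial}_1v=0$ and
$\overline{\partial}_2v\not=0$.

{\it Step 1.} The double derivations $\overline{\partial}_1$ and
$\overline{\partial}_2$ commute. By (\ref{first kind}) and
Lemma \ref{admissible} (iii), $\overline{\partial}_2$ restricts to an admissible
double derivation of $C\langle v\rangle$. Lemma \ref{one variable} gives
$\overline{\partial}_2v\in C\otimes C$. Hence $\overline{\partial}_2$ has bidegree
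$(-1,0)$. There are no nonzero tensors of bidegree $(-1,1)$, so
$\overline{\partial}_2w=0$. Applying Lemma \ref{one variable} once more, we obtain
$\ker\overline{\partial}_2=C\langle w\rangle$.
Since $\partial_if_j=0$ for $i\not=j$, it follows that
\[
\overline{f}_1\in C\langle w\rangle,\quad
\overline{f}_2\in C\langle v\rangle,\quad
\overline{f}_3,\ldots,\overline{f}_n\in C\langle v\rangle\cap C\langle w\rangle=C.
\]
In particular, $f_3,\ldots,f_n\in C$. So every nonzero $g\in A$ is a polynomial
$\Phi$ in $z_1,\ldots,z_m$ and in those of $f_1,f_2$ which do not belong to $C$.
By Lemma \ref{independence}, the leading forms of all these elements freely
generate a subalgebra of $F$. Give the arguments $f_i$ the bidegrees $\nu(f_i)$
and take the component of $\Phi$ of largest bidegree. Its value on the leading
forms is nonzero, and therefore equals $\overline{g}$. We conclude that $G$ is
generated by $C$, $\overline{f}_1$, and $\overline{f}_2$.

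{\it Step 2.} The component of $G$ of bidegree $(1,0)$ is the $C$-bimodule $M$
generated by $uv$ and $vu$. By Step 1, the element $\overline{f}_2$ must have
bidegree $(1,0)$ and must generate $M$ as a $C$-bimodule. Order the words
$\alpha v\beta$, where $\alpha,\beta$ are words in $z_1,\ldots,z_m$, first by
$\alpha$ and then by $\beta$, and let $\alpha_0v\beta_0$ be the largest word of
$\overline{f}_2$. The largest word of $\alpha\overline{f}_2\beta$ is
$\alpha\alpha_0v\beta_0\beta$, and these words are different for different pairs
$(\alpha,\beta)$. Hence every nonzero element of $M$ contains a word with at least
$\vert\alpha_0\vert$ letters to the left of $v$. Since $vu\in M$, we obtain
$\alpha_0=1$, i.e., $\overline{f}_2\in vC$. By symmetry, $uv\in M$ gives
$\overline{f}_2\in Cv$. So $\overline{f}_2$ is a scalar multiple of $v$, and
$v\in M$. This is impossible: $u$ has no constant term, and so all words which
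occur in the elements of $M$ have length at least 2.

{\it Step 3.} Let $\partial$ be the partial derivative with respect to $x$ in the
initial basis $(x,y,z_1,\ldots,z_m)$. Then $\partial x=1\otimes 1$ and
$\partial w=1\otimes u$. Hence
\[
\nu(\partial)=\max\{(-1,0),(0,-1)\}=(0,-1).
\]
Therefore $\overline{\partial}$ annihilates $x=uv$, and $\partial$ is of the first
kind. By Steps 1 and 2, so are all partial derivatives of the initial basis.

The replacement (\ref{elementary step}) changes $\partial_i$ to
$\lambda^{-1}\partial_i$. So two consecutive bases of the chain have a common
partial derivative, up to a scalar. By induction, all partial derivatives of all
bases of the chain are of the first kind. The element $x+uw^2$ belongs to the last
basis and is annihilated by the partial derivative with respect to any other
element of this basis. By (\ref{first kind}), its leading form belongs to
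$C\langle v\rangle$. But $(0,2)>(1,0)$, and this leading form is $uw^2$.
Hence Case 2 cannot occur.
\end{proof}

Now we can prove the main result of the paper. The automorphisms in it have
integer coefficients, so we do not need to assume that the field is constructive.

\begin{theorem}\label{main theorem}
Let $n\geq 85$. From an input $I$ of the machine ${\mathcal M}$ one can effectively
construct $u\in{\mathbb Z}\langle z_1,\ldots,z_{n-2}\rangle$ such that, over any
field $K$, the following conditions are equivalent:

{\rm (i)} ${\mathcal M}$ halts on $I$;

{\rm (ii)} the automorphism $\sigma_u$ of
$K\langle x,y,z_1,\ldots,z_{n-2}\rangle$ is tame;

{\rm (iii)} the coordinate $\sigma_ux=x+u(xu-uy)^2$ is tame.

\noindent
Consequently, over any field, no algorithm decides whether a given automorphism of
the free associative algebra of rank $n$ is tame, and no algorithm decides whether
a given coordinate is tame.
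\end{theorem}

\begin{proof}
Since $m=n-2\geq 83$, we may rename the variables $z_1,\ldots,z_m$ as
\[
a,\ b,\ s_0,s_1,\ldots,s_{80},\ c_1,\ldots,c_{n-85}.
\]
We apply Lemma \ref{machine} to this alphabet. For each mode $\mu$ we define
\[
\ell_{\mu}=\sum_{j:\ \mu_j=\mu}\alpha_js_j\beta_j
-\sum_{j:\ \mu'_j=\mu}\alpha'_js_j\beta'_j.
\]
All coefficients of $\ell_{\mu}$ are equal to $0$ or $\pm 1$. Let
\begin{equation}\label{definition of u}
u=ab\,c_1\cdots c_{n-85}\prod_{\ell_{\mu}\not=0}\ell_{\mu},
\end{equation}
with the modes taken in some fixed order. Over any field $u$ is nonzero and has no
constant term, and its degree does not depend on the field.

$\text{(i)}\implies\text{(ii)}$. Take the cycle from Lemma \ref{machine} (ii).
Let $\psi$ be the automorphism of $C$ which fixes $a,b,s_0$ and all $c_i$, and
satisfies
\[
\psi s_j=s_j+\sum\gamma s_0\delta,\quad j=1,\ldots,80,
\]
where the sum is over the edges of the cycle of the form $(j,\gamma,\delta)$.
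The words $\gamma,\delta$ depend only on $a,b$, so $\psi$ is tame.
Consider the terms of $\psi\ell_{\mu}$ which contain $s_0$. Each edge of the cycle
which leaves a vertex $(\mu,\alpha,\beta)$ contributes $\alpha s_0\beta$, and each
edge which enters this vertex contributes $-\alpha s_0\beta$. This includes the
edge $(0,1,1)$, whose contribution is already present in $\ell_{\mu}$, and there
are no other terms with $s_0$. Along a cycle all contributions cancel. Hence
$\psi u$ does not depend on $s_0$, and $\sigma_u$ is tame by Lemma \ref{Smith}.

The implication $\text{(ii)}\implies\text{(iii)}$ is obvious.

$\text{(iii)}\implies\text{(i)}$. Let $\sigma_ux$ be the image of a variable under
a tame automorphism with a decomposition of height $D$, and let
$d=(\deg u+1)D^2$. Theorem \ref{criterion} gives a nonzero double derivation
$\Delta$ of $C$ which annihilates $a$, $b$, all $c_i$, and all $\ell_{\mu}$, and
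such that
\[
\Delta s_j=\sum_{\vert\gamma\vert+\vert\delta\vert\leq d}
\xi(j,\gamma,\delta)\,\gamma\otimes\delta,\quad \xi(j,\gamma,\delta)\in K.
\]
We consider $\xi$ as a function on the edges of $\Gamma$. Its support is finite,
and it is nonempty because $\Delta\not=0$. The coefficient of $\alpha\otimes\beta$
in $\Delta\ell_{\mu}$ is the sum of $\xi$ over the edges leaving
$(\mu,\alpha,\beta)$ minus the sum over the edges entering it.
Hence these two sums are equal at every vertex.

Let $\Gamma_0$ be the finite graph formed by the support of $\xi$ and the ends of
its edges. By the equality just obtained, every vertex of $\Gamma_0$ has valency at
least 2, a loop being counted twice. So $\Gamma_0$ has at least as many edges as
vertices. By Lemma \ref{machine} (i), every vertex of $\Gamma_0$ then has an
outgoing edge in $\Gamma_0$. Hence $\Gamma_0$ contains a directed cycle.
By Lemma \ref{machine} (iii), the machine halts on $I$, and the number $T$ of its
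steps satisfies
\begin{equation}\label{time bound}
T\leq(\deg u+1)D^2.
\end{equation}

The last statement of the theorem follows from the undecidability of the halting
problem for ${\mathcal M}$.
\end{proof}

\begin{remark}
The number 85 comes only from the size of ${\mathcal M}$, and we have not tried to
minimize it. A machine with $q$ states, $s$ tape symbols, and undecidable halting
problem gives the same result for $n\geq 2(q+1)(s+2)+5$. The automorphisms
$\sigma_u$ have the explicit inverses $\varepsilon_{-w^2}$. By Lemma \ref{Smith},
all of them become tame after one new variable is added. So the problem remains
undecidable if the inverse and a decomposition in rank $n+1$ are supplied together
with the automorphism.
\end{remark}

\section{Applications to equivalence and peak reduction}

In rank two, the algorithm of \cite{DY1} decides whether two elements are connected
by a sequence of affine and triangular automorphisms. In large rank this cannot be
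done even for elements which are already known to be automorphically equivalent.

\begin{corollary}
Let $K$ be any field and let $n\geq 85$. There is no algorithm which, given
$f\in K\langle x_1,\ldots,x_n\rangle$ together with an automorphism sending $x_1$
to $f$, decides whether $x_1$ and $f$ are equivalent under a tame automorphism.
\end{corollary}

\begin{proof}
Permutations of the variables are tame. So $f$ is equivalent to $x_1$ under a tame
automorphism if and only if it is a tame coordinate. Apply
Theorem \ref{main theorem} to $f=\sigma_ux$.
\end{proof}

A theory of reductions for tame automorphisms has to limit the growth of the degree
which is allowed before the degree starts to fall. The next statement shows that
no computable limit is sufficient, even if the number of steps is unrestricted.

\begin{corollary}\label{no peak reduction}
Let $K$ be any field, let $n\geq 85$, and let $h:{\mathbb N}\to{\mathbb N}$ be a
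recursive function. Then there is a tame automorphism $\varphi$ of
$K\langle x_1,\ldots,x_n\rangle$ such that every decomposition of $\varphi$ into
elementary automorphisms has height greater than $h(\deg\varphi)$. One can choose
$\varphi$ to be a product of at most $166$ elementary automorphisms.
\end{corollary}

\begin{proof}
Consider the automorphisms $\sigma_u$ with $u$ from (\ref{definition of u}).
Their degree $3\deg u+2$ is computable from the input $I$. Assume that each tame
one among them has a decomposition of height at most $h(\deg\sigma_u)$. By
(\ref{time bound}), if ${\mathcal M}$ halts on $I$, then it does so after at most
\[
(\deg u+1)\,h(3\deg u+2)^2
\]
steps. Running the machine for this number of steps would decide its halting
problem, which is a contradiction.

It remains to count the factors in the proof of Theorem \ref{main theorem}.
Each of $\psi$ and $\psi^{-1}$ is a product of at most 80 elementary automorphisms,
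and the commutator in the proof of Lemma \ref{Smith} is a product of 6.
\end{proof}

\begin{remark}
Theorem \ref{criterion} is valid in every rank $n\geq 3$. For example, it shows
that $\sigma_u$ is wild for $u=z_1\cdots z_m$. However, our simulation spends one
variable on each rule, and it does not settle the tameness problem for
$3\leq n\leq 84$. Nor does it apply to $K[x_1,\ldots,x_n]$. The two stacks of the
machine are the two tensor factors of $C\otimes C$, whereas over a commutative
polynomial algebra the existence of a nonzero kernel of a Jacobian matrix is
decided by computing its rank.
\end{remark}

\end{document}
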